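\documentclass[12pt]{article}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{Rem}{Remark}
\newtheorem{sats}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{kor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\overline\Omega}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cC}{{\cal C}}

\begin{document}

\title{Schauder estimates\\ for non-divergence H\"ormander operators\\
in domains with characteristic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In 1981 D.~Jerison \cite{J1}, \cite{J2} showed that the Schauder theory for the
sub-Laplacian on the Heisenberg group extends up to a non-characteristic
boundary, and that it may break down at a characteristic point even if the
boundary is analytic. The same question arises for the general Dirichlet problem
\begin{equation}\label{eq}
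\cL u\equiv a^{ij}(x)X_iX_ju+b^i(x)X_iu+b^0(x)u=f\quad\mbox{in }\Omega,
\qquad u|_{\partial\Omega}=0.
\end{equation}
Here $\Omega\subset\R^n$ is a bounded domain with $C^\infty$ boundary, and
$X_1,\dots,X_m$ are smooth real vector fields near $\Om$ whose commutators of
length at most $s$ span $\R^n$ at every point. The coefficients are real,
$a^{ij}=a^{ji}$, $b^0\le0$, and
\begin{equation}\label{ell}
\nu|\xi|^2\le a^{ij}\xi_i\xi_j\le\nu^{-1}|\xi|^2,\qquad \xi\in\R^m,\quad\nu>0.
\end{equation}
Let $d$ be the Carnot--Carath\'eodory distance of the fields, and let
$0<\alpha<1$. The spaces $C^\alpha_X(\Om)$ and $C^{2,\alpha}_X(\Om)$ have the norms
$$
\|f\|_\alpha=\sup_{\Om}|f|+\sup_{x,y\in\Om}\frac{|f(x)-f(y)|}{d(x,y)^\alpha},
\qquad \|u\|_{2,\alpha}=\sum_{j=0}^2\|X^ju\|_\alpha,
$$
where $X^ju$ is the collection of distributional derivatives of order $j$ along
the fields in $\Omega$. The coefficients of $\cL$ are assumed to lie in
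$C^\alpha_X(\Om)$. The problem is to decide when (\ref{eq}) has, for every
$f\in C^\alpha_X(\Om)$, a solution with
\begin{equation}\label{sch}
\|u\|_{2,\alpha}\le C\|f\|_\alpha .
\end{equation}

Write $\Omega=\{\rho>0\}$, where $\rho$ is smooth and $\nabla\rho\ne0$ on
$\partial\Omega$. The characteristic set is
$\Sigma=\{x\in\partial\Omega: X\rho(x)=0\}$. It is usually non-empty: in the
Heisenberg group every boundary homeomorphic to a sphere has a characteristic point.

Much is known away from $\Sigma$. Interior estimates are in \cite{RS}, \cite{Xu},
\cite{BB}, and smoothness up to $\partial\Omega\setminus\Sigma$ goes back to
\cite{KN}, \cite{De}. In Carnot groups, Schauder estimates at non-characteristic
points were obtained in \cite{BCC} under an additional geometric hypothesis, and
by Banerjee, Garofalo and Munive \cite{BGM} in general. Street's recent theory of
maximally subelliptic boundary value problems \cite{St1}, \cite{St2} also
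concerns non-characteristic points.

At $\Sigma$ the closest result is Jerison's \cite{J2}. It deals with isolated
characteristic points in the Heisenberg group, and shows that regularity depends
on homogeneous solutions in model domains such as paraboloids. First order bounds
under convexity or exterior ball conditions can be found in \cite{GV}, \cite{CGN}.
Abedin and Tralli \cite{AT} proved H\"older and Lipschitz estimates at
characteristic points for non-divergence operators on the Heisenberg group. They
also obtained a second order expansion at the characteristic point of a
half-space when $f$ is suitably weighted, and they describe the Schauder theory
at characteristic points as incomplete.

We give a necessary and sufficient condition for (\ref{sch}). For $x_0\in\Sigma$ put
$$
A^{ij}=a^{ij}(x_0),\qquad M_{ij}=X_iX_j\rho(x_0),\qquad
\beta(x_0)=A^{ij}M_{ij}=\cL\rho(x_0).
$$
Thus $\beta$ is Fichera's function, see \cite{OR}. In the space of points
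$(\xi,\tau)\in\R^m\times\R$ consider
\begin{equation}\label{model}
Y_i=M_{ij}\,\partial_{\xi_j}+\xi_i\,\partial_\tau,\qquad \cM=A^{ij}Y_iY_j .
\end{equation}
Let ${\cal O}$ be the set of points reached from the origin by concatenating
integral curves of the $Y_i$, and let $\cC={\cal O}\cap\{\tau>0\}$. If
$\beta(x_0)<0$, there is at most one $\lambda>0$ for which the problem
\begin{equation}\label{hom}
\cM F=0,\ \ F>0\ \mbox{ in }\cC,\qquad F|_{\tau=0}=0,\qquad
F(r\xi,r^2\tau)=r^\lambda F(\xi,\tau)
\end{equation}
has a solution in $C^\infty(\overline\cC\setminus\{0\})$; see Lemma \ref{Lexp}.
We call this number $\lambda(x_0)$, and set $\lambda(x_0)=\infty$ if there is no
solution or $\cC$ is empty. Our condition is
\begin{equation}\label{cond}
\beta(x_0)<0\quad\mbox{and}\quad 2+\alpha<\lambda(x_0)
\qquad\mbox{for all }x_0\in\Sigma .
\end{equation}

Theorem \ref{Texist} shows that (\ref{cond}) implies unique solvability and
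(\ref{sch}). The step $s$ is arbitrary, and nothing is assumed about the size or
the structure of $\Sigma$. Theorem \ref{Tnec} shows that (\ref{cond}) is also
necessary, including the strict inequality at the endpoint, provided $M\ne0$ at
each point of $\Sigma$. This proviso always holds for $s=2$, since at a
characteristic point some commutator $[X_i,X_j]$ must be transversal to the
boundary. So the problem is settled for all smooth domains and all fields of
step two. For $s\ge3$ we leave open what happens at points where $M=0$.

Two consequences are derived in Section \ref{Ssolv}. In step two, (\ref{sch})
holds for some $\alpha>0$ exactly when $\beta<0$ on $\Sigma$. In any step and for
any $\alpha\in(0,1)$, it holds in all sufficiently small Euclidean balls.

The proof loosely resembles a scheme used by Kozlov and Nazarov \cite{KoNa} for parabolic
equations in a half-space. They cut off the singular kernel of the whole-space
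problem at the distance to the boundary. What remains is bounded, by means of
rescaled local estimates, with factors that decay at the boundary. For us the
non-characteristic problem takes the place of the whole space, the function
$$
h=(\rho+|X\rho|^2)^{1/2}
$$
takes the place of the distance, and potentials are used instead of kernels. The
singular part, cut off at the scale $h(x)$, is estimated in Section \ref{Snon}.
The remainder is estimated in Section \ref{Schar}: after a multiple of $\rho$ is
subtracted, it has size $h(x)^{2+\alpha}$. This decay comes from barriers of the
form $F(X\rho,\rho)$, constructed in Section \ref{Smodel}. Since they depend only
on $\rho$ and $X\rho$, they are insensitive to the step and to the shape of
$\Sigma$. The principle that a homogeneous model solution governs regularity is
that of Kondrat'ev \cite{Kon} and Jerison \cite{J2}. The use of $\rho$ itself as
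a barrier is classical, see \cite{OR}.

\medskip

Throughout, repeated indices are summed from $1$ to $m$, and $B(x,r)$ is a ball
for the distance $d$. For $e\in\R^m$ we put $X_e=e^iX_i$, and $X^I$ is a product
of $|I|$ fields. The letters $C$, $c$ stand for positive constants which may
change from line to line, and $a\asymp b$ means $ca\le b\le Ca$. For $B=B(x,r)$
we use the scaled norms
$$
|g|_{\alpha;B}=\sup_{B\cap\Om}|g|
+r^\alpha\sup_{y,z\in B\cap\Om}\frac{|g(y)-g(z)|}{d(y,z)^\alpha},\qquad
|u|_{2,\alpha;B}=\sum_{j=0}^2r^j|X^ju|_{\alpha;B}.
$$

\section{The estimates away from the characteristic set}\label{Snon}

We start with two known facts. The first is due to Nagel, Stein and Wainger
\cite{NSW}; for the form given here see also \cite{SS}. Let $\mathbb B$ be the
Euclidean unit ball in $\R^n$.

\begin{prop}\label{PNSW}
Near $\Om$ one has $c|x-y|\le d(x,y)\le C|x-y|^{1/s}$. There is $r_0>0$ such that
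the following holds uniformly in $x\in\Om$ and $0<r\le r_0$. First,
$|B(x,2r)|\le C|B(x,r)|$. Second, there is a smooth diffeomorphism
$\Phi=\Phi_{x,r}$ of $\mathbb B$ onto an open subset of $B(x,r)$, with
$\Phi(0)=x$, such that the fields $Z_j=\Phi^*(rX_j)$ are bounded in every
$C^k(\mathbb B)$, and at each point some $n$ of their commutators of length at
most $s$ have determinant at least $c$ in absolute value.
\end{prop}

In particular, Euclidean derivatives in $\mathbb B$ are combinations of the $Z^I$
with uniformly smooth coefficients. Since the $Z_j$ are bounded, we also have
\begin{equation}\label{balls}
B(x,car)\subset\Phi(a\mathbb B),\qquad
|\Phi^{-1}(y)-\Phi^{-1}(z)|\le C\,d(y,z)/r
\end{equation}
for $0<a\le1$ and $y,z\in\Phi(\frac12\mathbb B)$. Transplanting a fixed cut-off
function by $\Phi$, we get $\chi_{x,r}\in C_0^\infty(B(x,r))$ such that
$0\le\chi_{x,r}\le1$, $\chi_{x,r}=1$ on $B(x,cr)$, and
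$|X^I\chi_{x,r}|\le C_Ir^{-|I|}$. For $0\le t\le r_0/2$ put
$$
D_{x,t}=t+\sum_{t\le2^{-k}\le r_0}2^{-k}(1-\chi_{x,2^{-k}}).
$$
Near any point other than $x$ only boundedly many terms are non-constant. Hence
\begin{equation}\label{D}
D_{x,t}\asymp t+d(x,\cdot),\qquad |X^jD_{x,t}|\le CD_{x,t}^{1-j},\quad j=1,2,
\end{equation}
in $B(x,r_0)$, with the point $x$ removed if $t=0$.

The second fact is Bony's maximum principle \cite{Bo}.

\begin{prop}\label{Pmax}
Let $G\subset\Omega$ be open, $w\in C(\overline G)$ and $Xw,X^2w\in C(G)$. If
$\cL w\ge0$ in $G$ and $w\le0$ on $\partial G$, then $w\le0$ in $G$.
\end{prop}

Bony's proof applies in this class. Indeed, $w$ is twice continuously
differentiable along the integral curves of each $X_e$, so $\cL w\le0$ at a
positive local maximum. This fact and the boundedness of the coefficients are all
that Hopf's barrier argument needs. It shows that the set where a positive
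maximum is attained is invariant under the flows of the $X_j$. By Chow's theorem
this set contains a component of $G$, which is impossible.

Integrating $X^2\rho$ and then $X\rho$ along horizontal curves, we find
\begin{equation}\label{h}
h(y)\le C\big(h(x)+d(x,y)\big),\qquad x,y\in\Om .
\end{equation}
Thus $h\asymp h(x)$ on $B(x,ch(x))\cap\Om$. The next lemma says that on such
balls the boundary is uniformly non-characteristic. In it $A$ is any constant
symmetric matrix satisfying (\ref{ell}), and $\cL_A=A^{ij}X_iX_j$.

\begin{lem}\label{Lloc}
There are $c_0>0$, $\theta\in(0,1/2]$ and an integer $N_0$ with the following
properties. Let $x\in\Om\setminus\Sigma$, $r\le c_0h(x)$, $B=B(x,r)$,
$B'=B(x,\theta r)$, and let $g\in C^\infty(\Om\setminus\Sigma)$.

{\rm(i)} If $v\in C^\infty(\Omega\cap B)$, $v/\rho$ is bounded and $\cL_Av=g$,
then $v\in C^\infty(\Om\cap B')$, and for $y,z\in\Om\cap B'$, $j\le2$,
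\begin{multline*}
r^j|X^jv(y)|+r^{j+1}\frac{|X^jv(y)-X^jv(z)|}{d(y,z)}\\
\le C\Big(\sup_{\Omega\cap B}|v|
+\sum_{|I|\le N_0}r^{2+|I|}\sup_{\Omega\cap B}|X^Ig|\Big).
\end{multline*}

{\rm(ii)} There is $w\in C^\infty(\Omega\cap B')$ such that $w/\rho$ is bounded,
$\cL_Aw=g$, and $|w|\le Cr^2\sup_{\Omega\cap B}|g|$.
\end{lem}

\begin{proof}
Let $\theta_1$ be a small constant. Suppose first that $d(x,x')<\theta_1r$ for
some $x'\in\partial\Omega$. Put $\Phi=\Phi_{x',r/2}$ and
$R=(\rho\circ\Phi)/(rh(x'))$. If $c_0$ is small, then $|X\rho|\asymp h(x')$ on
$B(x',r/2)$. Therefore
$$
R(0)=0,\qquad |ZR|\asymp1,\qquad
|Z^IR|\le C_I\,r/h(x')\le C_I\quad\mbox{for }|I|\ge2 .
$$
So $R$ is bounded in every $C^k(\mathbb B)$ and $|\nabla R|\ge c$. In a ball of
fixed radius we can take $R$ as the coordinate $y_n$. Then $\Omega$ becomes a
half-ball, and a constant multiple of $r^2\cL_A$ becomes $P=A^{ij}Z_iZ_j$, with
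$|Zy_n|\ge c$. By (\ref{balls}), for small $\theta_1$ and $\theta\le\theta_1$ the
set $B'$ lies in the concentric ball of half the radius. Now (i) follows from
Lemma \ref{Lapp} in the Appendix and (\ref{balls}).

For (ii), let $\widetilde g$ be the transformed right-hand side. Solve
$(P+\varepsilon\Delta)w_\varepsilon=\widetilde g$ in the half-ball with zero
boundary values. For a large fixed $k$ we have
$(P+\varepsilon\Delta)(1-e^{-ky_n})\le-c$. Hence
$|w_\varepsilon|\le Cy_n\sup|\widetilde g|$. A weak-$*$ limit as
$\varepsilon\to0$ solves $Pw=\widetilde g$, obeys the same bound, and is smooth
by H\"ormander's theorem \cite{Ho}.

If there is no such $x'$, then $B(x,\theta_1r)\subset\Omega$ and we use
$\Phi_{x,\theta_1r}$. Statement (i) follows from the interior part of Lemma
\ref{Lapp}. The uniform rank condition gives $\sum_j|Z_j(0)|\ge c$. So after a
rotation $|Zy_1|\ge c$ in a ball of fixed radius, and (ii) follows as before with
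the barrier $1-e^{-k(y_1+1)}$. It remains to take $\theta$ small enough.
\end{proof}

By (\ref{h}) we can fix $c_1>0$ such that, whenever $r\le c_1h(x)$, Lemma
\ref{Lloc} applies to every ball $B(y,t)$ with $y\in\Om\cap B(x,r)$ and $t\le r$.
We now decompose the part of the solution generated at scales below $r$. The
summation over scales follows Wang \cite{W}.

\begin{lem}\label{Lconst}
Let $u\in C^\infty(\Om\setminus\Sigma)$ vanish on $\partial\Omega\setminus\Sigma$.
If $r\le c_1h(x)$ and $B=B(x,r)$, then
$$
|u|_{2,\alpha;B(x,r/2)}\le C\Big(\sup_{\Omega\cap B}|u|+r^2|\cL_Au|_{\alpha;B}\Big).
$$
\end{lem}

\begin{proof}
Put $g=\cL_Au$, and write the expression in brackets as $Kr^{2+\alpha}$. Let
$y\in\Om\cap B(x,r/2)$ and $r_k=\theta^kr/2$, $k\ge0$. Lemma \ref{Lloc}(ii) gives
functions $w_k^y$ with
$$
\cL_Aw^y_k=g-g(y),\qquad |w^y_k|\le CKr_k^{2+\alpha}
\qquad\mbox{in }\Omega\cap B(y,r_{k+1}).
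$$
Set $v_0=u-w^y_0$ and $v_k=w^y_{k-1}-w^y_k$ for $k\ge1$. Then $\cL_Av_0=g(y)$ and
$\cL_Av_k=0$ for $k\ge1$. By Lemma \ref{Lloc}(i), for $j\le2$ and
$z\in\Om\cap B(y,r_{k+2})$,
\begin{equation}\label{vk}
|X^jv_k(z)|\le CKr_k^{2+\alpha-j},\qquad
|X^jv_k(y)-X^jv_k(z)|\le CKr_k^{1+\alpha-j}d(y,z).
\end{equation}
Since $g$ is smooth, the same lemma shows that $X^jw_k^y(y)\to0$ as
$k\to\infty$. Summing (\ref{vk}), we obtain
\begin{equation}\label{wk}
|X^ju(y)|\le CKr^{2+\alpha-j},\qquad |X^jw^y_k(y)|\le CKr_k^{2+\alpha-j}.
\end{equation}

Let $z\in\Om\cap B(x,r/2)$ and $\delta=d(y,z)>0$. If $\delta\ge r_3$, the H\"older
quotient is bounded by (\ref{wk}). Otherwise choose $k$ with
$r_{k+4}\le\delta<r_{k+3}$ and write
\begin{multline*}
X^ju(y)-X^ju(z)=\sum_{l=0}^k\big(X^jv_l(y)-X^jv_l(z)\big)\\
+X^jw_k^y(y)-X^jw_k^z(z)+X^j(w^z_k-w^y_k)(z).
\end{multline*}
By (\ref{vk}) and $\alpha<1$, the sum is at most $CKr^{2-j}\delta^\alpha$. By
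(\ref{wk}), so are the next two terms. Finally,
$\cL_A(w^z_k-w^y_k)=g(y)-g(z)$ in $\Omega\cap B(z,r_{k+2})$, and Lemma
\ref{Lloc}(i) bounds the last term by $CKr_k^{2+\alpha-j}$.
\end{proof}

For Carnot groups, an estimate of the following kind is proved in \cite{BGM}. We
need it for general fields, with a constant that stays bounded near $\Sigma$.

\begin{sats}\label{Tnon}
There is $c_2>0$ such that, for $u$ as in Lemma {\rm\ref{Lconst}},
$r\le c_2h(x)$ and $B=B(x,r)$,
\begin{equation}\label{non}
|u|_{2,\alpha;B(x,r/2)}\le C\Big(\sup_{\Omega\cap B}|u|+r^2|\cL u|_{\alpha;B}\Big).
\end{equation}
The constants $c_2$ and $C$ depend on the coefficients only through $\nu$ and a
bound for their norms in $C^\alpha_X(\Om)$.
\end{sats}

\begin{proof}
Denote the expression in brackets by $K$. For $y\in\Om\cap B$ put
$t_y=(r-d(x,y))/2$, and let $S=\sup_y|u|_{2,\alpha;B(y,t_y)}$. This number is
finite because $u$ is smooth. With $A=a(y)$ we have
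$$
t_y^2\,|\cL_Au|_{\alpha;B(y,t_y)}\le K+Cr^\alpha S .
$$
Lemma \ref{Lconst} gives $|u|_{2,\alpha;B(y,t_y/2)}\le C(K+r^\alpha S)$ for every
$y$. If $z\in B(y,t_y)$, then $t_y/2\le t_z\le3t_y/2$. Therefore
$$
|u|_{2,\alpha;B(y,t_y)}\le C\sup_{z\in\Om\cap B(y,t_y)}|u|_{2,\alpha;B(z,t_z/2)}
\le C(K+r^\alpha S).
$$
Since $h$ is bounded, a small $c_2$ makes $Cr^\alpha\le1/2$. Then $S\le CK$, and
$y=x$ gives (\ref{non}).
\end{proof}

\section{The model problem in a half-space}\label{Smodel}

In this section $A$ is a symmetric matrix satisfying (\ref{ell}), and $M$ is a real
matrix with $\beta=A^{ij}M_{ij}<0$. Homogeneity refers to the dilations
$(\xi,\tau)\mapsto(r\xi,r^2\tau)$. We put
$$
N=(|\xi|^4+\tau^2)^{1/4},\qquad \mathbb H=\{\tau\ge0\}\setminus\{0\}.
$$
By (\ref{model}),
$$
Y_i\tau=\xi_i,\qquad \cM\tau=\beta,\qquad [Y_i,Y_j]=(M_{ij}-M_{ji})\,\partial_\tau .
$$
Let ${\cal V}$ be the span of the rows of $M$. There are two cases.

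If $M$ is not symmetric, the $Y_i$ satisfy H\"ormander's condition on
${\cal V}\times\R$. So ${\cal O}={\cal V}\times\R$, and $\cC$ is connected.

If $M$ is symmetric, let $M^{-1}$ be its inverse on ${\cal V}$. The function
$\tau-\frac12\xi\cdot M^{-1}\xi$ is annihilated by the $Y_i$ on ${\cal V}\times\R$.
Hence
$$
{\cal O}=\{(\xi,\tau):\ \xi\in{\cal V},\ \tau=\tfrac12\,\xi\cdot M^{-1}\xi\},
$$
and the $Y_i$ span the tangent spaces of ${\cal O}$. If $M\le0$, then
${\cal O}\cap\mathbb H$ is empty. Otherwise $M$ is indefinite, and $\cC$ has
either one component or two components interchanged by $\xi\mapsto-\xi$.

In both cases ${\cal O}\cap\mathbb H=\overline\cC\setminus\{0\}$. Let $\Gamma$ be
the set of $\gamma\ge0$ for which there is a smooth positive function $\psi$ on
${\cal O}\cap\mathbb H$, homogeneous of degree $\gamma$, such that
$\cM(\tau\psi)<0$ on ${\cal O}\cap\mathbb H$. If $\cC$ is empty, then
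$\Gamma=[0,\infty)$.

\begin{lem}\label{Lexp}
We have $\Gamma=[0,\gamma_*)$ with $0<\gamma_*\le\infty$. The number $\gamma_*$
has a positive lower bound depending only on $\nu$, an upper bound for $|M|$ and
a lower bound for $|\beta|$. If $\cC\ne\emptyset$, then {\rm(\ref{hom})} is
solvable for $\lambda>0$ if and only if $\lambda=2+\gamma_*<\infty$. For any
solution, $F/\tau$ is smooth and positive on ${\cal O}\cap\mathbb H$.
\end{lem}

\begin{proof}
We may assume $\cC\ne\emptyset$. For $0\le\gamma\le1$ we have
$\cM(\tau N^\gamma)=N^\gamma(\beta+O(\gamma))$, which gives the lower bound.
Multiplying $\psi$ by a small power of $N$ shows that $\Gamma$ is open in
$[0,\infty)$. For $\psi>0$ and $t>0$,
\begin{equation}\label{power}
\cM(\tau\psi^t)=t\psi^{t-1}\cM(\tau\psi)+(1-t)\beta\psi^t
+t(t-1)\tau\psi^{t-2}A^{ij}Y_i\psi\,Y_j\psi .
\end{equation}
Taking $t<1$, we see that $\Gamma$ is an interval.

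Let $S={\cal O}\cap\{N=1\}$ and $S_+=S\cap\{\tau\ge0\}$. We identify functions on
$S$ with homogeneous functions of degree zero, and define $P_\gamma$ by
$\cM(N^{2+\gamma}\varphi)=N^\gamma P_\gamma\varphi$. The fields $NY_i$ commute
with dilations, so they induce fields on $S$ satisfying H\"ormander's condition.
With respect to these fields $P_\gamma$ has the form (\ref{eq}), with smooth
coefficients which are polynomials in $\gamma$ and with no sign condition on the
last one. The boundary of the compact manifold $S_+$ is non-characteristic,
because $Y\tau=\xi\ne0$ there. So Lemma \ref{Lapp} applies in local charts.

Let $\varphi\ge0$ be a smooth solution of $P_\gamma\varphi=0$ vanishing on
$\partial S_+$. By Bony's strong maximum principle, on each component of $S_+$
either $\varphi\equiv0$ or $\varphi>0$ in the interior. In the second case,
comparison with a multiple of $e^{k\tau}-1$ near $\partial S_+$ gives
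$\varphi\ge c\tau$. This proves the last assertion of the lemma.

Suppose $F$ solves (\ref{hom}), and let $\gamma\in\Gamma$, with the corresponding
function $\psi$. The maximum principle in $\cC\cap\{N<R\}$ gives
$F\le CR^{\lambda-2-\gamma}\tau\psi$ there. Letting $R\to\infty$, we conclude that
$\lambda\ge2+\gamma$. Hence $\lambda\ge2+\gamma_*$. On the other hand,
(\ref{power}) with $\psi=F/\tau$ shows that $t(\lambda-2)\in\Gamma$ for
$0<t<1$. Thus $\lambda=2+\gamma_*$.

It remains to construct a solution when $\gamma_*<\infty$. Let $\gamma\in\Gamma$,
and let $\Delta_S$ be the Laplacian of a Riemannian metric on $S$. For small
$\varepsilon,\delta>0$ the function $\tau\psi+\delta$ is a positive strict
supersolution of the elliptic operator $P_\gamma+\varepsilon\Delta_S$. So the
Dirichlet problem $(P_\gamma+\varepsilon\Delta_S)\varphi=-1$,
$\varphi|_{\partial S_+}=0$ is solvable, and by comparison
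$c\tau\le\varphi\le C_\gamma\tau$. Here $c$ is independent of $\varepsilon$ and
$\gamma$, and $C_\gamma$ is independent of $\varepsilon$. A weak-$*$ limit as
$\varepsilon\to0$ gives $\varphi_\gamma$ with
$$
P_\gamma\varphi_\gamma=-1,\qquad c\tau\le\varphi_\gamma\le C_\gamma\tau .
$$
It belongs to $C^\infty(S_+)$ by H\"ormander's theorem and Lemma \ref{Lapp}.

Let $\gamma\uparrow\gamma_*$. If $\max\varphi_\gamma$ were bounded along a
sequence, Lemma \ref{Lapp} would give a smooth limit $\varphi\ge c\tau$ with
$P_{\gamma_*}\varphi=-1$ and zero boundary values. This would mean
$\gamma_*\in\Gamma$, which is false. Hence a subsequence of
$\varphi_\gamma/\max\varphi_\gamma$ converges to a non-trivial $\varphi\ge0$ with
$P_{\gamma_*}\varphi=0$ and $\varphi|_{\partial S_+}=0$. The operator $\cM$ is
invariant under $\xi\mapsto-\xi$. So
$F=N^{2+\gamma_*}\big(\varphi(\xi,\tau)+\varphi(-\xi,\tau)\big)$ is positive on all
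of $\cC$ and solves (\ref{hom}).
\end{proof}

In the domain $\Omega$ the point $(X\rho,\rho)$ need not lie on ${\cal O}$. We
therefore need barriers in the whole half-space.

\begin{lem}\label{Lbar}
Let $0<\gamma<2$.

{\rm(i)} If $\gamma<\gamma_*$, there is a positive $\psi\in C^\infty(\mathbb H)$,
homogeneous of degree $\gamma$, such that $\cM(\tau\psi)<0$ in $\mathbb H$.

{\rm(ii)} If $\gamma>\gamma_*$, there is $\psi\in C^\infty(\mathbb H)$,
homogeneous of degree $\gamma$ and positive at some point of $\cC$, such that
$\cM(\tau\psi)>0$ in $\mathbb H$.
\end{lem}

\begin{proof}
Such functions exist on ${\cal O}\cap\mathbb H$. In case (i) this is the
definition of $\Gamma$. In case (ii) take $\psi=(F/\tau)^{\gamma/\gamma_*}$ and use
(\ref{power}) with $t>1$.

We extend $\psi$ in two steps, each from a manifold $E$ to a larger one $E'$. The
first step is needed only for symmetric $M$. In it
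$$
E={\cal O},\qquad E'={\cal V}\times\R,\qquad
q=(\tau-\tfrac12\,\xi\cdot M^{-1}\xi)^2 .
$$
In the second step
$$
E={\cal V}\times\R,\qquad E'=\R^m\times\R,\qquad q={\rm dist}(\xi,{\cal V})^4 .
$$
Each time the $Y_i$ are tangent to $E$ and $E'$. The polynomial $q\ge0$ is
homogeneous of degree $4$, its zero set in $E'$ is $E$, and $Y_iq=0$ on $E'$.

Extend $\psi$ to a smooth homogeneous function on $E'\cap\mathbb H$, keeping it
positive in case (i). Let $T=E'\cap\mathbb H\cap\{N=1\}$. On $T\cap E$ the function
$\cM(\tau\psi)$ has the required strict sign. As $T$ is compact and $\beta<0$,
for large $C_0$ the function $\cM(\tau\psi)\pm C_0\beta q^{\gamma/4}$ has this sign
on all of $T$. Here the upper sign refers to (i) and the lower one to (ii).

Put $q_\varepsilon=q+\varepsilon N^4$. On $T$ we have $q_\varepsilon\ge\varepsilon$
and $|Yq_\varepsilon|+|Y^2q_\varepsilon|\le C\varepsilon$. Therefore
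$$
|Yq_\varepsilon^{\gamma/4}|+|Y^2q_\varepsilon^{\gamma/4}|\le C\varepsilon^{\gamma/4},
$$
and $\cM(\tau q_\varepsilon^{\gamma/4})\to\beta q^{\gamma/4}$ uniformly on $T$ as
$\varepsilon\to0$. For small $\varepsilon$ the function
$\psi\pm C_0q_\varepsilon^{\gamma/4}$ has the required properties on
$E'\cap\mathbb H$. In case (ii) it stays positive at the given point of $\cC$,
because $q=0$ there.
\end{proof}

\section{The estimates near the characteristic set}\label{Schar}

Let $x_0\in\Sigma$, and let $\psi\in C^\infty(\mathbb H)$ be homogeneous of degree
$\gamma>0$. The function $W=\rho\,\psi(X\rho,\rho)$ is smooth in $\Omega$,
continuous in $\Om$, and vanishes on $\partial\Omega$. By the chain rule, $X_i$
acts on functions of $(X\rho,\rho)$ as $Y_i$ does, with $M$ replaced by
$X^2\rho(x)$. Since $N(X\rho,\rho)\asymp h$, we get $|XW|\le Ch^{1+\gamma}$ and
\begin{equation}\label{trans}
\big|\cL W-\cM(\tau\psi)(X\rho,\rho)\big|
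\le C\big(h+|a-A|+|X^2\rho-M|\big)\,h^\gamma .
\end{equation}
The factor in brackets tends to zero as $x\to x_0$. So a strict sign of
$\cM(\tau\psi)$ in $\mathbb H$ passes to $\cL W$ near $x_0$.

\begin{lem}\label{LV}
Suppose {\rm(\ref{cond})} holds. Then there are $h_0,r_1>0$ such that
$\cL\rho\le-c$ on $\{h<h_0\}$ and the following is true. If $0<h(x)<h_0$ and
$D=D_{x,h(x)}$, there is a function $V$, smooth in $G=\Omega\cap B(x,r_1)$ and
continuous in $\overline G$, with
$$
V\asymp\rho D^\alpha,\qquad \cL V\le-D^\alpha\qquad\mbox{in }G.
$$
\end{lem}

\begin{proof}
By Lemma \ref{Lbar}(i) with $\gamma=\alpha$ and (\ref{trans}), each point of
$\Sigma$ has a neighbourhood in which
\begin{equation}\label{W}
\cL\rho\le-c,\qquad W\asymp\rho h^\alpha,\qquad \cL W\le-ch^\alpha
\end{equation}
for a suitable $W$. Cover $\Sigma$ by finitely many such neighbourhoods. If $h_0$
and $r_1$ are small, every ball $B(x,r_1)$ with $h(x)<h_0$ lies in one of them.

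In $G$ we have $h\le CD$ by (\ref{h}), and also $|X\rho|\le h$, $\rho\le h^2$.
Hence (\ref{D}) gives
$$
\cL(\rho D^\alpha)\le-cD^\alpha+ChD^{\alpha-1}\le-\frac c2\,D^\alpha+C'h^\alpha .
$$
For the last inequality, consider separately the points where $h/D$ is small and
the remaining ones. In view of (\ref{W}), we can take
$V=C_1(\rho D^\alpha+C_2W)$ with large $C_1$ and $C_2$.
\end{proof}

We can now combine the estimates at small and large scales.

\begin{sats}\label{Tapr}
Suppose {\rm(\ref{cond})} holds. Let $u\in C(\Om)\cap C^\infty(\Om\setminus\Sigma)$
solve {\rm(\ref{eq})} with $f\in C^\alpha_X(\Om)$. Then $u\in C^{2,\alpha}_X(\Om)$,
\begin{equation}\label{apr}
\|u\|_{2,\alpha}\le C\big(\|f\|_\alpha+\sup_\Omega|u|\big),
\end{equation}
and
\begin{equation}\label{onS}
X_iX_ju=\frac f\beta\,X_iX_j\rho\qquad\mbox{on }\Sigma .
\end{equation}
The same constant $C$ serves for all operators of the form {\rm(\ref{eq})} whose
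coefficients obey {\rm(\ref{ell})} and a fixed bound in $C^\alpha_X(\Om)$, and are
sufficiently close to those of $\cL$ in the uniform norm.
\end{sats}

\begin{proof}
Put $K=\|f\|_\alpha+\sup|u|$.\medskip

Step 1. {\em Decay at the boundary}. We have
\begin{equation}\label{collar}
\cL(1-e^{-k\rho})\le
ke^{-k\rho}\big(a^{ij}X_iX_j\rho+b^iX_i\rho-k\nu|X\rho|^2\big).
\end{equation}
Since $\beta<0$ on $\Sigma$, for large $k$ the right-hand side is negative on
$\partial\Omega$, and hence at most $-c$ in a layer $\{0\le\rho\le\rho_0\}$.
Proposition \ref{Pmax} in this layer gives $|u|\le CK\rho$ in $\Omega$.\medskip

Step 2. {\em Decay at the characteristic set}. On $\{h<h_0\}$ put
$\kappa=f/\cL\rho$. Its H\"older norm on this set is at most $CK$. Fix $x$ with
$0<h(x)<h_0$, and let $v=u-\kappa(x)\rho$. The function
$\cL v=f-\kappa(x)\cL\rho$ vanishes at $x$ and has H\"older norm at most $CK$. So
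$|\cL v|\le CKD^\alpha$ in $G$. By Step 1, $|v|\le CKV$ on $\partial G$. Lemma
\ref{LV} and Proposition \ref{Pmax} yield
$$
|v|\le CK\rho D^\alpha\qquad\mbox{in }G .
$$
Let $r=c_2h(x)$; we may assume $r\le r_1$. On $B(x,r)\cap\Omega$ we have
$|v|\le CKr^{2+\alpha}$, and $|\cL v|_{\alpha;B(x,r)}\le CKr^\alpha$. By Theorem
\ref{Tnon},
\begin{equation}\label{key}
|u-\kappa(x)\rho|_{2,\alpha;B(x,r/2)}\le CKh(x)^{2+\alpha}.
\end{equation}
In particular,
\begin{equation}\label{point}
|X^ju(x)-\kappa(x)X^j\rho(x)|\le CKh(x)^{2+\alpha-j},\qquad j\le2 .
\end{equation}

Step 3. {\em The global norm}. If $h(x)\ge h_0$, we apply Theorem \ref{Tnon} to
$u$ itself. Together with (\ref{key}), this shows that for each
$x\in\Om\setminus\Sigma$ the functions $X^ju$, $j\le2$, and their H\"older
quotients are bounded by $CK$ on $B(x,c_2h(x)/2)\cap\Om$.

It remains to consider $y,z\in\Om\setminus\Sigma$ with $h(z)\le h(y)$ and
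$d(y,z)\ge c_2h(y)/2$. If $h(y)\ge h_0$, the bound for $\sup|X^ju|$ suffices.
Otherwise (\ref{point}) holds at both points, and
$$
|X^ju(y)-X^ju(z)|\le|(\kappa X^j\rho)(y)-(\kappa X^j\rho)(z)|+CKh(y)^\alpha
\le CKd(y,z)^\alpha .
$$
Thus $X^ju$ extends continuously to $\Om$, and (\ref{apr}) holds. Formula
(\ref{onS}) follows from (\ref{point}).

Finally, by (\ref{trans}) and (\ref{collar}), the finitely many inequalities
(\ref{W}) and the bound in Step 1 survive a small uniform perturbation of the
coefficients. This proves the last assertion.
\end{proof}

\section{Solvability of the Dirichlet problem}\label{Ssolv}

\subsection{Sufficiency of the condition}

\begin{sats}\label{Texist}
Let $0<\alpha<1$, and suppose {\rm(\ref{cond})} holds. Then for every
$f\in C^\alpha_X(\Om)$ problem {\rm(\ref{eq})} has a unique solution
$u\in C^{2,\alpha}_X(\Om)$. It satisfies {\rm(\ref{sch})} and {\rm(\ref{onS})}.
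\end{sats}

\begin{proof}
Uniqueness follows from Proposition \ref{Pmax}.

We approximate the data by smooth functions. Choose a maximal $cr$-separated set
$\{x_l\}$ in $\Om$, with $c$ so small that $\sum_l\chi_{x_l,r}\ge1$ on $\Om$. The
balls $B(x_l,r)$ have bounded overlap by Proposition \ref{PNSW}. For
$g\in C^\alpha_X(\Om)$ put
$$
g_r=\sum_lg(x_l)\chi_{x_l,r}\Big/\sum_l\chi_{x_l,r}.
$$
This function is smooth on $\Om$. It satisfies $|g_r-g|\le Cr^\alpha\|g\|_\alpha$,
and $|g_r(y)-g_r(z)|\le Cr^{\alpha-1}\|g\|_\alpha\,d(y,z)$ for $d(y,z)\le r$. Hence
$\|g_r\|_\alpha\le C\|g\|_\alpha$. Apply this with $r=1/k$ to $f$ and to the
coefficients, and subtract $1/k$ from the last coefficient. We obtain functions
$f_k$ and operators $\cL_k$ with smooth coefficients. They satisfy (\ref{ell}),
and $b^0_k\le-1/k$.

Fix a large $k$. The elliptic problem $(\cL_k+\varepsilon\Delta)u=f_k$,
$u|_{\partial\Omega}=0$ has a smooth solution with $|u|\le k\sup|f_k|$. The
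barrier in (\ref{collar}) gives $|u|\le C_k\rho$, uniformly for small
$\varepsilon$. A weak-$*$ limit $u_k$ solves $\cL_ku_k=f_k$ and obeys
$|u_k|\le C_k\rho$. By H\"ormander's theorem and Lemma \ref{Lapp}, it belongs to
$C(\Om)\cap C^\infty(\Om\setminus\Sigma)$. Theorem \ref{Tapr} now gives
$$
\|u_k\|_{2,\alpha}\le C\big(\|f\|_\alpha+\sup|u_k|\big)
$$
with $C$ independent of $k$.

Suppose $\sup|u_k|$ is unbounded. Then a subsequence of $u_k/\sup|u_k|$ converges
uniformly, together with its derivatives $X^j$, $j\le2$, to a non-zero solution of
(\ref{eq}) with $f=0$. This contradicts uniqueness. So the $u_k$ are bounded in
$C^{2,\alpha}_X(\Om)$, and a subsequence converges in the same sense to a solution
$u\in C^{2,\alpha}_X(\Om)$. Formula (\ref{onS}) passes to the limit. Estimate
(\ref{sch}) follows from the bounded inverse theorem.
\end{proof}

\begin{Rem}
{\rm A boundary condition $u=\varphi$ with $\varphi\in C^{2,\alpha}_X(\Om)$ is
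reduced to the one in (\ref{eq}) by subtracting $\varphi$. No compatibility
between $f$ and $\varphi$ on $\Sigma$ is required.}
\end{Rem}

\subsection{Necessity of the condition}

\begin{sats}\label{Tnec}
Let $0<\alpha<1$, and let $X^2\rho\ne0$ at each point of $\Sigma$. If
{\rm(\ref{eq})} has a solution in $C^{2,\alpha}_X(\Om)$ for every
$f\in C^\alpha_X(\Om)$, then {\rm(\ref{cond})} holds.
\end{sats}

\begin{proof}
Step 1. {\em The sign of $\beta$}. Suppose $\beta(x_0)\ge0$ at some
$x_0\in\Sigma$, and let $u\in C^{2,\alpha}_X(\Om)$ be the solution for $f=-1$. Put
$$
H=h^2+|x-x_0|^2,\qquad w=\rho\log(C_0/H),\qquad C_0=3\max_{\Om}H .
$$
We have $|XH|\le CH^{1/2}$, $|X^2H|\le C$ and $\rho+|X\rho|^2\le H$. Therefore
$$
\cL w=\log(C_0/H)\,\cL\rho+O(1).
$$
Moreover, $\cL\rho\ge\beta(x_0)-Cd(x,x_0)^\alpha\ge-CH^{\alpha/(2s)}$. So
$\cL w\ge-C$. The function $w$ extends continuously by zero to $\partial\Omega$,
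and Proposition \ref{Pmax} gives
\begin{equation}\label{log}
u\ge c\rho\log(C_0/H)\qquad\mbox{in }\Omega .
\end{equation}

If $M$ is not symmetric, some field $T=[X_i,X_j]$ has $T\rho(x_0)>0$. Since $Tu$ is
bounded, $u\le C\rho$ on the integral curve of $T$ entering $\Omega$ at $x_0$. This
contradicts (\ref{log}).

If $M$ is symmetric, then $M\ne0$ and $\beta(x_0)\ge0$ imply $e\cdot Me>0$ for some
$e$. On the curve $t\mapsto\exp(tX_e)x_0$ we have $\rho\asymp t^2$ for small $|t|$.
The restriction of $u$ to this curve is non-negative, vanishes at $t=0$, and has a
Lipschitz derivative. So it is at most $Ct^2$, again contradicting (\ref{log}).
Thus $\beta<0$ on $\Sigma$.\medskip

Step 2. {\em A supersolution with extra decay}. Fix $x_0\in\Sigma$, and let
$u\in C^{2,\alpha}_X(\Om)$ be the solution for $f=-d(\cdot,x_0)^\alpha$. Then
$u\ge0$. By Step 1 and Lemma \ref{Lexp}, condition (\ref{cond}) holds with some
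small $\alpha'\in(0,\alpha]$ in place of $\alpha$. Theorem \ref{Texist} with this
exponent shows that (\ref{onS}) holds for $u$. Hence $X^2u(x_0)=0$. With
$D=D_{x_0,0}$, it follows that $|X^2u|\le CD^\alpha$ near $x_0$.

Since $\beta(x_0)<0$, the open set $\{e:e\cdot Me<0\}$ is non-empty and so contains
a basis of $\R^m$. Let $e$ belong to this basis, and let $y\in\Omega$ be near $x_0$.
Along the integral curve of $X_e$ through $y$ we have $X_e^2\rho\le-c$. So this
curve reaches $\partial\Omega$ in both directions within time $Ch(y)\le CD(y)$. The
function $u$ vanishes at both ends, and Rolle's theorem gives
$$
|Xu|\le CD^{1+\alpha},\qquad u\le CD^{2+\alpha}\qquad\mbox{near }x_0 .
$$
Put $U=uD^\varepsilon$. By (\ref{D}), for a small fixed $\varepsilon\in(0,1)$ and
small $r_2$,
\begin{equation}\label{U}
0\le U\le CD^{2+\alpha+\varepsilon},\qquad
\cL U\le(-c+C\varepsilon)D^{\alpha+\varepsilon}\le-\frac c2\,D^{\alpha+\varepsilon}
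\end{equation}
in $G=\Omega\cap B(x_0,r_2)$.\medskip

Step 3. {\em Comparison with a subsolution}. Suppose
$\gamma_*=\lambda(x_0)-2\le\alpha$. Choose $\gamma\in(\gamma_*,\alpha+\varepsilon)$,
take $\psi$ from Lemma \ref{Lbar}(ii), and put $W=\rho\,\psi(X\rho,\rho)$. By
(\ref{trans}), we can decrease $r_2$ so that $\cL W\ge0$ in $G$. Let
$\chi=\chi_{x_0,r_2}$. The functions $W$ and $XW$ are bounded, so $\cL(\chi W)$ is
bounded from below in $G$. It is also non-negative near $x_0$. By (\ref{U}) and
Proposition \ref{Pmax}, $\chi W\le CU$ in $G$. Thus
\begin{equation}\label{up}
W\le Cd(\cdot,x_0)^{2+\alpha+\varepsilon}\qquad\mbox{near }x_0 .
\end{equation}

Let $(\xi^0,\tau^0)\in\cC$ be a point where $\psi>0$. It is reached from the origin
by following some fields $Y_{i_1},\dots,Y_{i_l}$ for times $t_1,\dots,t_l$. Let
$y_r$ be the point reached from $x_0$ by following $rX_{i_1},\dots,rX_{i_l}$ for
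the same times. Then $d(y_r,x_0)\le Cr$. Along the flow of $rX_i$ the quantities
$\xi=X\rho/r$ and $\tau=\rho/r^2$ satisfy
$$
\dot\xi_j=M_{ij}+O(r),\qquad\dot\tau=\xi_i .
$$
Hence their values at $y_r$ tend to $(\xi^0,\tau^0)$ as $r\to0$. For small $r$ we
get $y_r\in\Omega$ and $W(y_r)\ge cr^{2+\gamma}$. Since $\gamma<\alpha+\varepsilon$,
this contradicts (\ref{up}).
\end{proof}

\subsection{Consequences and examples}

By Lemma \ref{Lexp}, $\inf_\Sigma\lambda>2$ whenever $\beta<0$ on $\Sigma$. So
Theorems \ref{Texist} and \ref{Tnec} give the following.

\begin{kor}
Let $s=2$, and let the coefficients be H\"older continuous. If $\cL\rho<0$ on
$\Sigma$, then {\rm(\ref{eq})} is uniquely solvable with the estimate
{\rm(\ref{sch})} for all sufficiently small $\alpha>0$. Otherwise this is false for
every $\alpha>0$ for which the coefficients lie in $C^\alpha_X(\Om)$.
\end{kor}

\begin{kor}
Let $s$ and $\alpha\in(0,1)$ be arbitrary. Suppose the assumptions on the fields
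and the coefficients hold in a neighbourhood of a point $x_1$. Then the conclusion
of Theorem {\rm\ref{Texist}} holds in the Euclidean ball $\{|x-x_1|<R\}$ for all
sufficiently small $R$.
\end{kor}

\begin{proof}
For $\rho=R^2-|x-x_1|^2$ we have $X^2\rho=M^0+O(R)$ on the sphere, where
$M^0_{ij}=-2X_i(x_1)\cdot X_j(x_1)$. The matrix $M^0$ is symmetric, non-positive
and non-zero. So for the pair $(a(x_1),M^0)$ we have $\beta<0$, $\cC=\emptyset$ and
$\gamma_*=\infty$. Take $\psi$ from Lemma \ref{Lbar}(i) with $\gamma=\alpha$. The
inequalities $\beta<0$ and $\cM(\tau\psi)<0$ in $\mathbb H$ persist for all nearby
pairs $(A,M)$. For such pairs $\alpha\in\Gamma$, and (\ref{cond}) follows.
\end{proof}

The restriction on $\alpha$ does occur in simple domains. Let $\cL$ be the
sub-Laplacian on the Heisenberg group, with coordinates
$(z,t)=(x,y,t)\in\R^{2\ell}\times\R$ and fields
$\partial_{x_j}+2y_j\partial_t$, $\partial_{y_j}-2x_j\partial_t$. The ball
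$\{|z|^2+t^2<R^2\}$ has two characteristic points. At each of them the model
problem is equivalent to the problem for $\cL$ in Jerison's paraboloid
$\{t>|z|^2/(2R)\}$. On functions of $t$ and $\sigma=|z|^2$,
$$
\cL=4\sigma\Big(\partial_\sigma^2+\frac\ell\sigma\,\partial_\sigma+\partial_t^2\Big).
$$
Hence $\lambda=2\mu$, where $\mu>1$ is the degree of the positive homogeneous
harmonic function vanishing on the boundary of the circular cone
$\{(\zeta,t)\in\R^{\ell+1}\times\R:\ t>|\zeta|/(2R)\}$. So (\ref{sch}) holds in
the ball exactly for $\alpha<2\mu-2$, and this bound tends to zero as
$R\to\infty$. For the Kor\'anyi ball $\{|z|^4+t^2<1\}$ we have $\beta=0$ at the
poles, and (\ref{sch}) fails for every $\alpha$.

\section{Appendix. Local estimates at a flat boundary}

The following lemma is a quantitative form of the boundary regularity theorem of
Kohn and Nirenberg \cite{KN} and Derridj \cite{De}. We include the proof because
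the uniformity of the constants is essential above. Let $Z_1,\dots,Z_m$ be smooth
fields in $\mathbb B$ satisfying the rank condition of Proposition \ref{PNSW}. Let
$$
P=a^{ij}Z_iZ_j+b^iZ_i+b^0
$$
have smooth coefficients, with $a^{ij}=a^{ji}$ subject to (\ref{ell}). We put
$\mathbb B_+=\mathbb B\cap\{y_n>0\}$.

\begin{lem}\label{Lapp}
Suppose $|Zy_n|\ge c$ in $\mathbb B$. Let $v\in C^\infty(\mathbb B_+)$, let $v/y_n$
be bounded, and let $Pv=g\in C^\infty(\overline{\mathbb B_+})$. Then $v$ is smooth
on the closure of $\frac12\mathbb B_+$, and for each $k$ there is $k'$ such that
$$
\|v\|_{C^k(\frac12\mathbb B_+)}\le
C\big(\sup_{\mathbb B_+}|v|+\|g\|_{C^{k'}(\mathbb B_+)}\big).
$$
The constant depends only on $k$, $n$, $m$, $s$, $\nu$, the lower bounds for
$|Zy_n|$ and for the determinants, and finitely many derivatives of the fields
and the coefficients. The same estimate holds for smooth solutions in the whole
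ball $\mathbb B$, with no assumptions involving $y_n$.
\end{lem}

\begin{proof}
We use the subelliptic estimate
\begin{equation}\label{sub}
\|w\|_{H^\varepsilon}\le C\Big(\sum_j\|Z_jw\|+\|w\|\Big),\qquad
w\in C_0^\infty(\tfrac34\mathbb B),
\end{equation}
where $\|\cdot\|$ is the $L_2$-norm; see \cite{Ho}, \cite{Ko}. In Kohn's proof
$\varepsilon>0$ depends only on $s$, and $C$ only on the quantities listed above.

Replacing $Z$ by $a^{1/2}Z$, we may assume $a^{ij}=\delta^{ij}$. Put
$$
p_j=Z_jy_n,\qquad T_0=|p|^{-2}p_jZ_j,\qquad T_j=|p|^{-1}(Z_j-p_jT_0).
$$
Then $T_0y_n=1$, $T_jy_n=0$ for $j\ge1$, and $p_jT_j=0$. The fields $Z_j$ and
$T_0,\dots,T_m$ are smooth linear combinations of each other. In a neighbourhood
of fixed size of a boundary point, keep $y_n$ and choose the other coordinates $y'$
constant along $T_0$. Then $T_0=\partial_{y_n}$, and after division by $|p|^2$ the
equation reads
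\begin{equation}\label{flat}
\sum_{j=0}^m(T_j^2+e_jT_j)v+ev=\widetilde g
\end{equation}
with smooth $e_j$, $e$. Below $\zeta$, $\zeta_1$ are cut-off functions in this
neighbourhood, $\zeta_1=1$ near ${\rm supp}\,\zeta$, and norms are taken over
$\{y_n>0\}$.

Let $\eta$ be smooth, $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. Multiply
(\ref{flat}) by $\zeta^2\eta^2(y_n/\delta)v$ and integrate by parts. The term
$\delta^{-2}\int_{y_n<2\delta}\zeta^2v^2$ tends to zero with $\delta$, because
$v/y_n$ is bounded. Hence
$\sum_j\|\zeta T_jv\|\le C(\|\zeta_1v\|+\|\zeta_1\widetilde g\|)$.

Let $\Lambda=(1-\Delta_{y'})^{1/2}$, and let $J_\delta$ be a mollifier in $y'$.
Suppose we know that $\Lambda^t(\zeta_1v)\in L_2$ for some $t\ge0$. Put
$E=\zeta_1\Lambda^tJ_\delta\zeta$. By (\ref{flat}), $Ev$ belongs to $H^2$, and it
vanishes for $y_n=0$. Each $T_j$ is either tangential or equal to
$\partial_{y_n}$. So its commutator with a pseudodifferential operator of order $t$
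in $y'$, depending smoothly on $y_n$, is again such an operator. We have
$$
T_j^2E=ET_j^2+2T_j[T_j,E]-[T_j,[T_j,E]],\qquad Ee_jT_j=T_jEe_j+[Ee_j,T_j].
$$
These identities and (\ref{flat}) give
$$
\sum_{j=0}^mT_j^2Ev=E\widetilde g+\sum_{j=0}^mT_jE_j(\zeta_1v)+E'(\zeta_1v),
$$
where $E_j$ and $E'$ are tangential operators of order $t$, uniformly in $\delta$.
Multiplying by $Ev$ and integrating by parts, we obtain
$$
\sum_{j=0}^m\|T_jEv\|\le
C\big(\|\Lambda^t(\zeta_1v)\|+\|\Lambda^t(\zeta_1\widetilde g)\|\big).
$$
Apply (\ref{sub}) to the extension of $Ev$ by zero and let $\delta\to0$. This
bounds $\|\Lambda^{t+\varepsilon}(\zeta v)\|$ by the same right-hand side.

Starting from $t=0$ and iterating, we estimate all tangential derivatives of $v$
and of $\partial_{y_n}v$ in $L_2$. Equation (\ref{flat}) then gives the higher
normal derivatives, and the embedding theorem gives the $C^k$ bound near the
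boundary point. At interior points the same argument applies to the original
equation, with $\Lambda$ and $J_\delta$ acting in all variables. A finite covering
completes the proof.
\end{proof}

\end{document}
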